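\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\QCSP}{\mathrm{QCSP}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\PiCSP}{\Pi_2\text{-}\mathrm{CSP}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\ab}{\trianglelefteq}
\newcommand{\lo}[1]{\underline{#1}}

\title{The complexity of quantified constraints on three elements,\\ and the collapse of alternation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\A$ be a relational structure with a finite signature on a three-element domain. We prove that the quantified constraint satisfaction problem $\QCSP(\A)$ is in P, NP-complete, co-NP-complete or Pspace-complete, and we describe the boundaries between these cases. Such a classification was previously known only for structures with all constants. The boundary between P and co-NP-complete is given by a Horn condition on a family of Boolean relations attached to $\A$.

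On the way we prove, for every finite domain, that $\QCSP(\A)$ is either Pspace-complete or polynomially equivalent to its restriction to $\forall\exists$-sentences. This answers two questions of Zhuk.

Finally, we present a three-element structure with exponentially generated powers whose QCSP is in P, but becomes co-NP-complete when constants are added.
\end{abstract}

\section{Introduction}

The \emph{constraint satisfaction problem} $\CSP(\A)$ asks whether a sentence built from $\exists$, $\wedge$ and $=$ holds in a fixed finite structure $\A$. Its complexity was classified for two-element domains by Schaefer \cite{Schaefer}, for three-element domains by Bulatov \cite{Bulatov3}, and in general by Bulatov and Zhuk \cite{Bulatov,ZhukCSP}. In the \emph{quantified} problem $\QCSP(\A)$ the sentence may also use $\forall$. Here a classification of all structures has been available only on two elements, where each problem is in P or is Pspace-complete.

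Algebraic work on the QCSP has centred on the number of tuples needed to generate $A^n$ under the polymorphisms $\Pol(\A)$. This number grows either polynomially or exponentially \cite{ZhukGap}, and one speaks of polynomially or exponentially generated powers (PGP or EGP). Chen \cite{Meditations} conjectured that, for structures with all constants, PGP gives membership in NP and EGP gives Pspace-completeness. Carvalho, Martin and Zhuk \cite{CMZ} proved a version for infinite signatures, with co-NP-hardness in place of Pspace-completeness. Zhuk and Martin \cite{ZM} then refuted the original conjecture and classified the three-element structures \emph{with all constants}. The problem for arbitrary three-element structures is described as wide open in \cite{ZhukPi2}. Our main result settles it.

\begin{theorem}\label{thm:three}
Let $\A$ be a structure with a finite signature on a three-element domain. Then $\QCSP(\A)$ is in P, NP-complete, co-NP-complete or Pspace-complete.
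\end{theorem}

The boundaries are given in Theorem~\ref{thm:precise}. The list does not persist on larger domains, since there is a DP-complete QCSP on four elements \cite{ZM}.

One step of the proof works for all finite domains. Write $\PiCSP(\A)$ for the restriction of $\QCSP(\A)$ to sentences in which all universal quantifiers come first.

\begin{theorem}\label{thm:collapse}
Let $\A$ be a finite structure with a finite signature. Either $\QCSP(\A)$ is Pspace-complete, or it is polynomially equivalent to $\PiCSP(\A)$.
\end{theorem}

Zhuk \cite{ZhukPi2} proved that every QCSP is Pspace-complete or lies in $\Pi_2^{\mathrm P}$. He asked whether a $\Pi_2^{\mathrm P}$-complete QCSP has a $\Pi_2^{\mathrm P}$-complete $\forall\exists$-restriction, and more generally whether a QCSP in $\Pi_2^{\mathrm P}$ is equivalent to that restriction (Questions 6 and 7 there). By Theorem~\ref{thm:collapse} both answers are positive, provided $\Pi_2^{\mathrm P}\neq\mathrm{Pspace}$. We also record the answer to his Question 5(4).

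\begin{corollary}\label{cor:conp}
For every finite structure $\A$ with a finite signature, $\QCSP(\A)$ is NP-hard or in co-NP.
\end{corollary}

\subsection{The absence of constants}

For the CSP one may pass to a core and add constants. For the QCSP this would change the range of the universal quantifier. We can imitate the constants $0$ and $1$ by two outermost universal variables $z_0,z_1$. However, a gadget designed for $(z_0,z_1)=(0,1)$ must then remain satisfiable for all other values of these variables. This requirement can prevent gadgets from being combined, and Section~\ref{sec:example} shows that it produces a kind of tractability which does not occur with constants.

We therefore work with \emph{total} relations, those in which every input has some output. Outside the PGP and Pspace-complete cases, every input turns out to have a least output, in an order that places $2$ below $0$ and $1$. The Boolean inputs on which this least output takes a given Boolean value form a Boolean relation. Schaefer's theorem, applied to these relations, gives co-NP-hardness unless they are all Horn or all dual Horn. In those two cases we give a polynomial algorithm.

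\subsection{Related work}

The algebraic study of three-element QCSPs with constants began with Chen \cite{Chen08,Chen11}. The idea of playing $2$ unless forced, and that of computing from the instance a small set of universal assignments to be tested, come from \cite{ZM}. We do not use the classification of that paper. The PGP case without constants is due to Zhuk \cite{ZhukPGP}, and we quote it.

Section~\ref{sec:collapse} owes its plan to \cite{ZhukPi2}, from which we also quote a sufficient condition for Pspace-hardness. Lemmas~\ref{lem:trees} and~\ref{lem:small} recast the two main steps of that paper, on arc consistency and on minimal tree-shaped refutations. We give short proofs by passing to the core of a power of $\A$, where known arguments about J\'onsson absorption \cite{KKMM,Brady} can be adapted. The further step needed for Theorem~\ref{thm:collapse} is that one $\forall\exists$-sentence of polynomial size contains all the minimal refutations at once.

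\section{Preliminaries}

Throughout, $\A$ has a finite signature and a finite domain $A$ of size $d\geq2$. A \emph{pH-formula} is built from atoms, including equalities, by $\wedge$, $\exists$ and $\forall$. A \emph{pp-formula} is one without $\forall$. \emph{Definable} means definable in $\A$ by a pH-formula without parameters. We use the following facts from \cite{BBCJK}. A relation is definable iff it is preserved by all surjective polymorphisms. Adding finitely many definable relations does not change the complexity of the QCSP. The quantified versions of 3-satisfiability, not-all-equal 3-satisfiability and 3-colouring are Pspace-complete.

Given a pH-formula $\phi$ and new variables $\alpha=(\alpha_1,\dots,\alpha_d)$, let $\phi^\alpha$ be the pp-formula obtained by replacing each $\forall x\,\chi(x)$ by $\bigwedge_j\chi(\alpha_j)$. In $\A$, the formula $\phi$ implies $\phi^\alpha$, and the two are equivalent when $\alpha$ lists $A$. In particular, $\phi$ is equivalent to $\forall\alpha\,\phi^\alpha$.

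\begin{theorem}[\cite{ZhukGap,ZhukPGP}]\label{thm:pgp}
$\Pol(\A)$ has PGP or EGP. In the first case $\QCSP(\A)$ is polynomially equivalent to the CSP of the power $\A^{A^A}$ with the $d$ projections as constants, and so is in P or NP-complete. In the second case, for every $m\geq d$, the tuples $(a_1,b_1,\dots,a_m,b_m)$ with $a_j=b_j$ for some $j$ do not generate $A^{2m}$.
\end{theorem}

Call $\A$ \emph{mighty} if there are definable relations $\Delta(z,\delta)$, $D(z,\delta,y)$, $P_0(z,\delta,y)$, $P_1(z,\delta,y)$ and $Q(z,\delta,\alpha,y,y')$, where $z,\delta,\alpha$ are tuples and $z$ has length $d$, with the following properties.
\begin{itemize}
\item For every $z$ there is $\delta$ with $\Delta(z,\delta)$.
\item Fix $(z,\delta)\in\Delta$. For each $\alpha$, the binary relation $Q_\alpha$ on $y,y'$ is an equivalence relation on the non-empty set $D$. It equals $D^2$ when $\alpha$ is a constant tuple. The sets $P_0$ and $P_1$ are classes of $\bigcap_\alpha Q_\alpha$.
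\item For some $z$, we have $P_0\neq P_1$ for all $\delta$ with $\Delta(z,\delta)$.
\end{itemize}
These relations form a ``mighty tuple I'' in the terminology of \cite{ZhukPi2}.

\begin{theorem}[\cite{ZhukPi2}]\label{thm:mighty}
If $\A$ is mighty, then $\QCSP(\A)$ is Pspace-complete.
\end{theorem}

\subsection{Trees and consistency}

Consider a finite set of constraints over a finite domain, each on distinct variables. A \emph{tree} over them is a conjunction of copies of these constraints whose incidence graph is a tree, and in which each variable is a copy of one original variable, its \emph{sort}. The constraints are \emph{consistent} on non-empty sets $D_v$, one for each original variable, if each constraint restricted to these sets projects onto $D_v$ for each of its variables $v$. In that case, in any tree, each value in $D_v$ for a variable of sort $v$ extends to a solution within these sets. Conversely, if all trees are satisfiable, then the constraints are consistent on sets that are pp-definable from them. This is the usual description of arc consistency \cite{FV}.

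\section{The collapse of alternation}\label{sec:collapse}

In this section we assume that $\A$ is not mighty, and we reduce $\QCSP(\A)$ to $\PiCSP(\A)$.

\subsection{A core and an absorption property}

Let $\B$ be the power of $\A$ whose co-ordinates are the maps $\zeta:A\to A$. For $a\in A$, let $z_a\in B$ be given by $z_a(\zeta)=\zeta(a)$. A pH-formula holds in $\B$ iff it holds in $\A$ at every co-ordinate. Let $\B^+$ be the expansion of $\B$ by all pH-definable relations and the constants $z_a$. Choose a retraction $r$ of $\B^+$ onto a core $C$, so that every endomorphism of $C$ is an automorphism. Let the tuple $\gamma$ list $C$. Note that every $z_a$ lies in $C$.

A relation on $C$ is \emph{good} if it has the form $\{t\in C^n:\B\models\phi(t,\gamma)\}$ for a pH-formula $\phi$. Singletons are good. Good relations are closed under pp-definitions over $C$, because $r$ moves existential witnesses into $C$. Write $E\ab F$ if, for some pH-formula $\phi$,
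\[
E=\{t\in C^n:\B\models\forall\alpha\,\phi(t,\gamma,\alpha)\},\qquad
F=\{t\in C^n:\B\models\forall x\,\phi(t,\gamma,x,\dots,x)\}.
\]
Then $E\subseteq F$, and both relations are good.

\begin{lemma}\label{lem:pp}
Take a pp-formula over good relations, and replace some of its relations $E$ by relations $F$ with $E\ab F$. The relations defined before and after the replacement are again related by $\ab$.

Moreover, the formula $\phi$ witnessing $E\ab F$ can be chosen with $\alpha$ of length $d$, so that in $\A$ it is equivalent to $\forall\alpha\,\phi$ when $\alpha$ lists $A$, and defines the same relation for all constant $\alpha$.
\end{lemma}

\begin{proof}
Each good $E$ satisfies $E\ab E$. Conjunction and substitution of variables are immediate, after padding the tuples $\alpha$ to a common length. To quantify a variable $w$ in $\phi(t,w,\delta,\beta)$, where $\delta$ is the place of $\gamma$ and $\beta$ has length $m$, use
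\[
\exists w\Bigl(\forall x\,\phi(t,w,\delta,x,\dots,x)\wedge\bigwedge_{\beta\in\{\alpha_1,\dots,\alpha_d\}^m}\phi(t,w,\delta,\beta)\Bigr).
\]
In $\A$ this is implied by $\exists w\forall\beta\,\phi$, and is equivalent to it when $\alpha$ lists $A$. For constant $\alpha$ it is equivalent to $\exists w\forall x\,\phi(t,w,\delta,x,\dots,x)$. Equivalences between pH-formulas pass to $\B$, so the first assertion follows. For the second, take $w$ to be a dummy variable.
\end{proof}

\begin{lemma}\label{lem:components}
If $E\ab F$ are reflexive binary relations on the same subset of $C$, then they have the same connected components as undirected graphs.
\end{lemma}

\begin{proof}
Let $b,c$ be connected in $F$, and take $\phi(y,y',\delta,\alpha)$ as in Lemma~\ref{lem:pp}. Let $\Delta$ be the smallest definable relation that holds of $((z_a)_{a\in A},\gamma)$ in $\B$. If $\Delta(z,\delta)$ holds in $\A$, then every pH-formula true of $\gamma$ in $\B$ is true of $\delta$ in $\A$. Write $\delta_b,\delta_c$ for the entries of $\delta$ in the positions of $b,c$.

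Working in $\A$, restrict $\phi(\cdot,\cdot,\delta,\alpha)$ to $\{y:\forall\beta\,\phi(y,y,\delta,\beta)\}$, and let $\sim_\alpha$ be the equivalence relation it generates on this set. By reflexivity, $\sim_\alpha$ is definable by zigzags of a fixed length. It is smallest when $\alpha$ lists $A$. It is the same for all constant $\alpha$, and for these it relates $\delta_b$ to $\delta_c$. Let $D$ be this common class, let $Q_\alpha$ be the restriction of $\sim_\alpha$ to $D$, and let $P_0,P_1$ be the classes of $\delta_b,\delta_c$ in $\bigcap_\alpha Q_\alpha$. The first two conditions for being mighty hold, so the third fails.

Thus for every $\zeta$ we can choose $\delta(\zeta)$, with $\Delta(\zeta,\delta(\zeta))$, for which $P_0=P_1$. These choices form a tuple $\delta$ over $B$ such that $\delta_b$ and $\delta_c$ are joined in $\B$ by a zigzag of edges of $\forall\alpha\,\phi(\cdot,\cdot,\delta,\alpha)$. By the choice of $\Delta$, the map $\gamma\mapsto\delta$ is a homomorphism from $C$ to $\B^+$. Its composition with $r$ is an automorphism $h$ of $C$. Now $h^{-1}r$ sends $\delta$ to $\gamma$, and sends the zigzag to one that connects $b$ and $c$ in $E$.
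\end{proof}

For a binary relation $E$, let $S+E$ and $S-E$ be the sets of successors and predecessors of elements of $S$. The first half of the next proof follows the finite case in \cite{KKMM}.

\begin{lemma}\label{lem:cut}
Let $E\ab F$ be binary, and let $S,T\subseteq C$ be disjoint with $S+E=S$ and $T-E=T$. Then $F$ has no edge from $S$ to $T$.
\end{lemma}

\begin{proof}
We first show that preorders $E\ab F$ on the same set coincide. Lemmas~\ref{lem:pp} and~\ref{lem:components} give $E\cap E^{-1}=F\cap F^{-1}$. Call this equivalence $\approx$. If $E\neq F$, choose $(b,c)\in F\setminus E$ so that the good set $I=\{y:bFy,\ yFc\}$ is as small as possible. Let $y\in I$. If $bEy$, then $(y,c)\in F\setminus E$, so minimality gives $yFb$, and $y\approx b$. If $yEb$, then again $y\approx b$. Hence the $\approx$-class of $b$ is a component of $E$ restricted to $I$, and it omits $c$. But $F$ restricted to $I$ is connected, contradicting Lemma~\ref{lem:components}.

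Now suppose that $(s,t)\in F\cap(S\times T)$. We can walk backwards from $s$ along $E$ to a cycle in $S$, and forwards from $t$ to a cycle in $T$. So for some $N$ there are $b\in S$ and $c\in T$ with $(b,b),(c,c)\in E^N$ and $(b,c)\in F^N$, where the powers denote composition. Restrict $E^N$ and $F^N$ to the elements with an $E^N$-loop, and take transitive closures. By Lemma~\ref{lem:pp} and the first paragraph these closures coincide. Thus there is an $E$-walk from $b$ to $c$, which contradicts $S+E=S$.
\end{proof}

The next lemma is a variant of the theorem that a subdirect relation which J\'onsson absorbs the diagonal meets it (see \cite[Section 3.9]{Brady}).

\begin{lemma}\label{lem:helly}
If $E_1,\dots,E_q\ab F$ are non-empty and have the same projection on each co-ordinate, then $E_1\cap\dots\cap E_q\neq\emptyset$.
\end{lemma}

\begin{proof}
View the $E_i$ as constraints on the same variables $1,\dots,m$. Choose minimal good sets $D_1,\dots,D_m$ on which they are consistent, and restrict the $E_i$ and $F$ to these sets. It suffices to show that all $D_j$ are singletons, so suppose not.

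A \emph{pattern} $p$ from $j$ to $l$ is a tree over $E_1,\dots,E_q,F$ with a root of sort $l$ and some marked variables of sort $j$. For $S\subseteq D_j$, let $p(S)$ be the set of values of the root in solutions whose marked variables lie in $S$. Patterns can be composed by attaching a copy of one at each marked variable of another. Let $p^F$ be $p$ with every $E_i$ replaced by $F$. If $l=j$, then $p^F(S)\supseteq S$, as one sees by using the same tuple of $F$ in every atom.

Consider the pairs $(j,S)$ with $S$ good and $\emptyset\neq S\subsetneq D_j$, preordered by reachability through patterns. Choose $(j,S)$ in a terminal class, with $|S|$ largest in that class. For patterns $p$ from $j$ to $j$ we claim:
\begin{itemize}
\item[(a)] if $p(S)\supsetneq S$, then $p(S)=D_j$;
\item[(b)] if $p(S)=S$, then $p^F(S)=S$.
\end{itemize}
The choice of $S$ gives (a). For (b), remove marks for as long as $p(S)=S$ remains true. This can only enlarge $p^F(S)$, and some mark remains. Let $e$ and $f$ be the relations between that variable and the root defined by $p$ and $p^F$, with the other marked variables kept in $S$. Then $e\ab f$ and $S+e=S$, while $D_j+e=D_j$ by (a). Each element of $D_j\setminus S$ therefore has an $e$-predecessor outside $S$, so there is an $e$-cycle outside $S$. Let $T$ consist of the elements from which this cycle is reachable. By Lemma~\ref{lem:cut}, the set $p^F(S)=S+f$ misses $T$. It equals $S$ by (a).

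By minimality of the $D_l$, some tree over the $E_i$ becomes unsatisfiable when certain variables of sort $j$ are restricted to $S$. Take a minimal set of such variables, make one of them the root, and mark the rest. For this pattern, $p(S)$ is non-empty and disjoint from $S$. As our class is terminal, $p'(p(S))=S$ for some pattern $p'$. Then (b) gives $p(S)\subseteq p^F(S)\subseteq p'^F(p^F(S))=S$, a contradiction.
\end{proof}

\subsection{Refutations by trees}

After adding dummy variables, an instance has the form
\[
\Phi=\exists y_0\forall x_1\exists y_1\dots\forall x_n\exists y_n\,\psi .
\]
For $i<n$ define the following formulas, with free variables $x_1,\dots,x_i,y_0,\dots,y_i$:
\begin{align*}
\Phi_i&=\forall x_{i+1}\exists y_{i+1}\dots\forall x_n\exists y_n\,\psi,\\
W_i&=\forall x\,\exists y_{i+1}\dots\exists y_n\,\psi[x_{i+1}:=x,\dots,x_n:=x],\\
V_i&=\forall x_{i+1}\exists y_{i+1}\,W_{i+1},
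\end{align*}
and put $\Phi_n=W_n=V_n=\psi$. A word $v\in A^i$ gives relations $\Phi_v,W_v,V_v$ on $y_0,\dots,y_i$. We read these over $A$ by setting $x_h=v_h$, or over $C$ by setting $x_h=z_{v_h}$ and evaluating in $\B$. Over $C$, the formulas $\Phi_i^\alpha$ and $V_i^\alpha$ show that
\[
\Phi_v\ab W_v\qquad\text{and}\qquad V_v\ab W_v .
\]
Introduce a variable for each word of length at most $n$, and regard these relations as constraints on the prefixes of $v$. Let $G_v$ be the single constraint that is the conjunction of the $V_u$ over all prefixes $u$ of $v$, including $v$. Let $H_v=G_v\wedge\Phi_v$.

A tree over such constraints is satisfiable over $C$ iff it is satisfiable in $\B$. This holds iff, for every $\zeta:A\to A$, the tree obtained by applying $\zeta$ to all letters is satisfiable over $A$. Thus all trees of a given shape are satisfiable over $C$ iff all are satisfiable over $A$.

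\begin{lemma}\label{lem:trees}
If every tree over the $G_v$ is satisfiable, then $\A\models\Phi$.
\end{lemma}

\begin{proof}
We show by downward induction on $i$ that every tree over $\{H_v:|v|=i\}$ is satisfiable. For $i=n$ we have $H_v=G_v$, and the case $i=0$ gives the lemma.

Assume the assertion for $i+1$ and work over $C$. The constraints $H_{va}$, with $|v|=i$ and $a\in A$, are consistent on good sets $D_u$. Let $E_{v,a}$ and $F_v$ be the restrictions to these sets of $G_v\wedge\exists y_{i+1}\Phi_{va}$ and of $G_v$. For fixed $a$, the $E_{v,a}$ are consistent on the $D_u$. Since $V_v$ implies $\exists y_{i+1}W_{va}$, Lemma~\ref{lem:pp} gives $E_{v,a}\ab F_v$.

Take a tree over the $H_v$ with $|v|=i$. Let $E_a$ be its set of solutions when each $H_v$ is replaced by $E_{v,a}$, and define $F$ likewise from the $F_v$. Lemma~\ref{lem:helly} gives an assignment in $\bigcap_aE_a$. Its co-ordinate at the identity map satisfies, over $A$, each constraint $G_v\wedge\bigwedge_{a\in A}\exists y_{i+1}\Phi_{va}$ of the tree. Over $A$ this constraint is $H_v$.
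\end{proof}

Put $L=3^{|C|}+1$. The \emph{tip} of an atom $G_v$ is its variable of sort $v$.

\begin{lemma}\label{lem:small}
If some tree over the $G_v$ is unsatisfiable, then there is an unsatisfiable one in which each variable lies in at most $|C|$ atoms, each tip lies in only one atom, and each path contains at most $L$ variables.
\end{lemma}

\begin{proof}
Work over $C$, and take an unsatisfiable tree with the least sum of arities. At any variable, each element of $C$ is excluded by some branch, so $|C|$ branches suffice.

Suppose that the tip of an atom $G_v$ lies in another atom $G_w$. Then $v$ is a prefix of $w$, and $G_w$ implies $G_v$ on the corresponding variables. Identify the variables of the first atom with these, and delete that atom. The result is a smaller unsatisfiable tree. So no tip is shared.

Next let $v=ua$, and weaken one atom $G_v$ to $G_u\wedge W_v$. Note that $G_v\ab G_u\wedge W_v$. Quantifying out the tip of the weakened atom leaves just $G_u$, so by minimality the weakened tree is satisfiable.

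Suppose there is a path $t_1,K_1,t_2,\dots,K_L,t_{L+1}$, with variables $t_s$ and atoms $K_s$. Let $T_s$ be the set of values of $t_s$ allowed by its branch through $K_s$, and let $S_s$ be the set allowed by the rest of the tree. These sets are disjoint, so $(S_s,T_s)=(S_{s'},T_{s'})=(S,T)$ for some $s<s'$. Take the branch at $t_s$ through $K_s$ and remove the branch at $t_{s'}$ through $K_{s'}$. What remains defines a relation $E$ between $t_s$ and $t_{s'}$ with $S+E=S$ and $T-E=T$. Weakening $K_s$ gives a relation $F$ with $E\ab F$. Since the weakened tree is satisfiable, $F$ has an edge from $S$ to $T$. This contradicts Lemma~\ref{lem:cut}.
\end{proof}

\subsection{The reduction}

\begin{proposition}\label{prop:collapse}
If $\A$ is not mighty, then $\QCSP(\A)$ reduces in polynomial time to $\PiCSP(\A)$.
\end{proposition}

\begin{proof}
The trees in Lemma~\ref{lem:small} have at most $M=((n+1)|C|)^{L+1}$ atoms. Let $\tau$ be the set of words of length at most $n$ over $\{0,1,\dots,M+d\}$ with at most $L+2$ non-zero letters. Its size is polynomial in $n$. Take a variable $y_p$ for each $p\in\tau$, and a variable $x_p$ for each non-empty $p\in\tau$. For $|p|=n$, obtain $\psi_p$ from $\psi$ by replacing $x_i,y_i$ with the variables of the prefix of $p$ of length $i$. Put
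\[
\Phi^*=\forall(x_p)_p\ \exists(y_p)_p\ \bigwedge_{p\in\tau,\ |p|=n}\psi_p .
\]
Skolem functions for $\Phi$, applied along each word, show that $\Phi$ implies $\Phi^*$.

Conversely, assume $\Phi^*$. By Lemmas~\ref{lem:trees} and~\ref{lem:small}, it suffices to satisfy over $A$ each tree of the kind described in Lemma~\ref{lem:small}. Number its atoms from $1$, and root it at an atom. We give each atom $G_v$ a word of length $|v|$, and send its variables to the prefixes of this word. The root receives a word of zeros. If atom number $j$ is attached to its parent at a variable that was sent to $p$, then it receives $pj0\cdots0$. Each word used is the image of just one variable and has at most $L$ non-zero letters. For each non-empty word $p$ used, set $x_p$ to the last letter of the sort of that variable.

The letters $M+1,\dots,M+d$ have not yet been used. Name them $\hat a$, for $a\in A$. For each word $p$ used and all $a,b\in A$, follow the word $p\hat a\hat b0\cdots0$, cut to length $n$, and give the $x$-variables after $p$ the values $a,b,b,\dots,b$. Assign the remaining $x$-variables arbitrarily. The values of the $y_p$ supplied by $\Phi^*$ now satisfy $V_u$ along every word that is the image of a variable of sort $u$. They therefore solve the tree.
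\end{proof}

Theorem~\ref{thm:collapse} follows from this proposition and Theorem~\ref{thm:mighty}.

\begin{proof}[Proof of Corollary~\ref{cor:conp}]
Evaluating $\forall\exists$-sentences with $d$ universal variables is the CSP of $\B$ with the constants $z_a$. By \cite{Bulatov,ZhukCSP} this is NP-complete or in P. In the first case $\QCSP(\A)$ is NP-hard. In the second case $\PiCSP(\A)$ is in co-NP, since a $\forall\exists$-sentence is false iff it is false after some identification of its universal variables to at most $d$. Now apply Theorem~\ref{thm:collapse}.
\end{proof}

\section{The three-element case}\label{sec:three}

From now on $A=\{0,1,2\}$. We call $0$ and $1$ \emph{Boolean}, and let $\neg$ swap them and fix $2$. Order $A$ by $2\sqsubset0$ and $2\sqsubset1$, and order tuples co-ordinatewise. Call $\A$ \emph{flat} if every surjective polymorphism $f$ has an argument $i$ such that $f(x)\sqsubseteq x_i$ for all $x$, or $f(x)\sqsubseteq\neg x_i$ for all $x$. A flat structure is \emph{twisted} if the second alternative occurs.

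A definable relation $R(X,Y)$, whose variables are divided into inputs $X$ and outputs $Y$, is \emph{total} if every fibre $R(X)=\{Y:R(X,Y)\}$ is non-empty. Call $\A$ \emph{tame} if it is flat, it is not mighty, and every fibre of every total relation has a least tuple. We denote this tuple by $\lo R(X)$. For a single output, either $\lo R(X)=2$ or the fibre is a Boolean singleton.

For tame $\A$, a \emph{polynomial} is a function obtained from some $\lo R$ with a single output by fixing some inputs to Boolean values. For a polynomial $g$ and Boolean $c$, the \emph{$c$-set} of $g$ is the set of Boolean tuples $X$ with $g(X)=c$. These sets are the \emph{value sets} of $\A$. Boolean relations closed under co-ordinatewise minimum are \emph{Horn}, and those closed under maximum are \emph{dual Horn}. The following is the precise form of Theorem~\ref{thm:three}.

\begin{theorem}\label{thm:precise}
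Let $\A$ be a three-element structure with a finite signature.
\begin{enumerate}
\item If $\Pol(\A)$ has PGP, then $\QCSP(\A)$ is in P or NP-complete, as in Theorem~\ref{thm:pgp}.
\item If $\Pol(\A)$ has EGP and no renaming of the elements makes $\A$ tame, then $\QCSP(\A)$ is Pspace-complete.
\item If $\A$ is tame and its value sets are all Horn or all dual Horn, then $\QCSP(\A)$ is in P.
\item For every other tame $\A$, $\QCSP(\A)$ is co-NP-complete.
\end{enumerate}
\end{theorem}

\subsection{Pspace-hardness}

\begin{lemma}\label{lem:flat}
If $\Pol(\A)$ has EGP, then $\A$ is flat after renaming or $\QCSP(\A)$ is Pspace-complete.
\end{lemma}

\begin{proof}
In this proof $f,h,h_i$ are surjective polymorphisms, and compositions use disjoint sets of variables. Say that $f$ \emph{separates} $a,b$ at $i$ if no tuple in $f^{-1}(a)$ agrees at position $i$ with a tuple in $f^{-1}(b)$. Call $\{a,b\}$ \emph{rigid} if every $f$ separates $a,b$ somewhere.

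Suppose that no pair is rigid, and fix for each pair an $f$ that does not separate it. A sufficiently long tuple $(a_1,b_1,\dots,a_m,b_m)$ repeats some pair at least as often as the arity of the corresponding $f$. Choose preimages under $f$ for all entries, so that those for the $i$th repetition agree at position $i$. This generates the tuple from tuples having an equal pair, contrary to Theorem~\ref{thm:pgp}.

Suppose that $\{0,1\}$ is the only rigid pair, and take any $f$. Assume that for each $i$ there are $u\in f^{-1}(0)$ and $v\in f^{-1}(1)$ with $\{u_i,v_i\}\neq\{0,1\}$. Choose $h_i$ not separating $u_i,v_i$. Then $f(h_1,h_2,\dots)$ does not separate $0,1$, a contradiction. So for some $i$ we always have $\{u_i,v_i\}=\{0,1\}$. This says that $\A$ is flat.

Finally, suppose that $\{0,1\}$ and $\{0,2\}$ are rigid. Call a partition of $A$ into two blocks \emph{projective} if, for every $f$, the block of $f(x)$ depends on only one argument. We show that one exists. If $\{0\}\mid\{1,2\}$ is not projective, then some $f$ separates $0,1$ at $i$ and $0,2$ at $j\neq i$. Let $P,Q$ be the projections of $f^{-1}(0)$ on $i,j$. Whenever $x_j\in Q$, the value $f(x)$ is $0$ if $x_i\in P$ and is $1$ otherwise. For any $h$, the operation $f(h,\dots,h)$ can therefore separate $0,1$ only at an argument of the $i$th copy of $h$, and that argument determines whether $h$ takes a value in $P$. So $P\mid A\setminus P$ is projective.

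If the block of $f(x)$ in a projective partition depends on $x_i$, then the partition induced on $x_i$ is also projective, as $f(h,\dots,h)$ shows. Hence, if there is just one projective partition, the ternary relation ``not all in one block'' is definable, and it encodes quantified not-all-equal satisfiability. If there are two, with singleton blocks $\{a\}$ and $\{b\}$, then the disjoint events $f(x)=a$ and $f(x)=b$ depend on the same argument. Each $f$ is then a permutation of one argument. So $\neq$ is definable, and it encodes quantified 3-colouring.
\end{proof}

Let $\A$ be flat. Then $\{2\}$ is definable. For $c\in\{0,1\}^m$ so is the relation
\[
N_c=\begin{cases}A^m\setminus\{c,\neg c\}&\text{if $\A$ is twisted,}\\ A^m\setminus\{c\}&\text{otherwise.}\end{cases}
\]
If $\A$ is twisted and $R$ is total, then
\begin{equation}\label{eq:twist}
\text{for each $u\in R(X)$ there is $u'\in R(\neg X)$ with $u'\sqsubseteq\neg u$.}
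\end{equation}
Indeed, take a surjective polymorphism with $f(x)\sqsubseteq\neg x_i$. Choosing a preimage for each entry, with $(2,\dots,2)$ for the entry $2$, we can write $\neg X=f(X^1,X^2,\dots)$ with $X^i=X$. Apply $f$ to tuples from the fibres $R(X^j)$, the $i$th of which is $u$.

\begin{lemma}\label{lem:least}
If $\A$ is flat and some fibre of a total relation has no least tuple, then $\QCSP(\A)$ is Pspace-complete.
\end{lemma}

\begin{proof}
Replace the input values $0,1,2$ of that fibre by $z_0$, $z_1$ and the definable constant $2$. We obtain a total relation $R(z_0,z_1,Y)$ for which the minimal tuples of $R(0,1)$ are $u,v_1,\dots,v_q$, with $q\geq1$.

Take a quantified 3-CNF sentence with no repeated variable in any clause. Our instance begins with $\forall z_0\forall z_1$ and then follows the given prefix. A universal variable $p$ becomes $\forall x_p$. An existential variable $p$ becomes $\exists Y_p$, with the constraint $R(z_0,z_1,Y_p)$. Say that $p$ \emph{shows} $1$ if $x_p=1$ or $Y_p\sqsupseteq u$, and that it shows $0$ if $x_p=0$ or $Y_p\sqsupseteq v_j$ for some $j$. For each clause, consider the event that $(z_0,z_1)=(0,1)$ and all variables of the clause show their falsifying values. This is a bounded disjunction of conditions, each saying that certain variables equal a Boolean tuple $c$. Impose $N_c$ for each such condition.

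If the given sentence is false, the universal player sets $(z_0,z_1)=(0,1)$ and follows his winning strategy, reading each $Y_p$ as a value that it shows.

Suppose that it is true. When $(z_0,z_1)=(0,1)$, the existential player follows her strategy, reading a universal $2$ as $0$, and playing $u$ for $1$ and $v_1$ for $0$. No variable shows an unintended value, so she wins. When $(z_0,z_1)=(1,0)$ and $\A$ is twisted, she simulates this play on the negated universal moves and converts her answers by \eqref{eq:twist}. An occurrence of $\neg c$ would give an occurrence of $c$ in the simulated play. In all other cases the constraints $N_c$ hold automatically, and the totality of $R$ suffices.
\end{proof}

With Theorem~\ref{thm:mighty}, these lemmas prove part 2 of Theorem~\ref{thm:precise}. \emph{For the rest of this section $\A$ is tame.}

\subsection{co-NP-membership}

\begin{lemma}\label{lem:basic}
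\begin{enumerate}
\item[(i)] A definable relation that contains all Boolean tuples is full. Thus totality need only be checked on Boolean inputs.
\item[(ii)] The functions $\lo R$ are monotone for $\sqsubseteq$, include the projections, and are closed under composition. If $\A$ is twisted, they commute with $\neg$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By induction on the arity, the relation is total with any one variable as the output. Each fibre containing $0$ and $1$ therefore contains $2$. Now use induction on the number of $2$s in a tuple.

(ii) Let $X\sqsubseteq X'$, and turn the inputs at which $X$ equals $2$ into outputs. In the resulting fibre, the least tuple has $2$ at all these positions and $\lo R(X)$ at the old output. Hence $\lo R(X)\sqsubseteq\lo R(X')$. By monotonicity, composing total relations composes their functions. The last assertion follows by applying \eqref{eq:twist} at $X$ and at $\neg X$.
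\end{proof}

By Proposition~\ref{prop:collapse} we need only consider sentences $\forall X\exists Y\,\psi$. Using equality atoms, we may assume that no atom repeats a variable. Let $k\geq2$ bound the arities of the atoms.

\emph{Propagation} at a Boolean tuple $X$ is the following polynomial-time procedure. Start with all of $Y$ equal to $2$. Take an atom, and consider the tuples of its relation that lie above the current values. If there is no least such tuple, fail. Otherwise raise the values to that tuple. Repeat until no atom causes a change or a failure. If there is no failure, the result is a solution of $\psi$.

An \emph{unfolding} of $\psi$ is a conjunction of copies of its atoms, on the variables $X$ and on copies of the variables $Y$, such that the atoms and the existential variables form a tree. Each solution of $\psi$ gives a solution of each unfolding. An unfolding is \emph{total} if it is satisfiable for every $X$. If a variable is chosen as its root, then a total unfolding $\theta$ defines a total relation with the root as output, and so a function $\lo\theta$. We also count each universal variable as a rooted unfolding without atoms.

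During propagation, call a Boolean value on an atom \emph{external} if it was not produced by that atom. The tuples of the relation lying above the external values are exactly those lying above all the current values. So each Boolean value is forced at $X$ by a rooted unfolding, its \emph{reason}. This consists of the atom that produced it, together with separate copies of the reasons for the values then external to that atom. When propagation is run on an unfolding, the reasons for the external values of an atom are subtrees that omit this atom.

\begin{lemma}\label{lem:obstruction}
If $\forall X\exists Y\,\psi$ is true, then propagation never fails. If it is false, then there are total rooted unfoldings $\theta_1,\dots,\theta_l$, with $l\leq k$, and Boolean values $c_1,\dots,c_l$, such that the set
\[
\Omega=\{X\text{ Boolean}:\lo{\theta_i}(X)=c_i\text{ for all }i\}
\]
is non-empty and, for each $X\in\Omega$, the formula $\psi$ is unsatisfiable at one of $X$, $\neg X$, $(0,\dots,0)$ and $(1,\dots,1)$.
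\end{lemma}

\begin{proof}
Suppose that propagation fails at an atom $K$, with external values $c_i$ and reasons $\theta_i$. Let $\eta$ be the unfolding formed by $K$ and the $\theta_i$. Assume that the $\theta_i$ are total. Then $\Omega$ contains the point of failure. At any $X\in\Omega$, the tuples taken by $K$ in solutions of $\eta$ are exactly those above the $c_i$, and there is no least one. Replace the universal variables by $z_0$ and $z_1$, according to their values in $X$. By tameness the resulting formula is not total. By Lemma~\ref{lem:basic} it is unsatisfiable for some Boolean $(z_0,z_1)$. So $\eta$, and with it $\psi$, is unsatisfiable at one of the four listed tuples.

If the sentence is true, then all unfoldings are total, so failure is impossible. If it is false, then it is false at a Boolean tuple, where propagation fails. By the preceding paragraph some unfolding is not total. Take one with the fewest atoms, and run propagation on it at a Boolean tuple where it is unsatisfiable. The reasons at the failure are smaller, and hence total. The preceding paragraph now gives the result.
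\end{proof}

In particular, the sentence is false iff propagation fails at some Boolean tuple. So $\QCSP(\A)$ is in co-NP.

\subsection{co-NP-hardness}

We need gadgets that test two conditions at once. Write $z=(z_0,z_1)$. For Boolean $a$, an \emph{$a$-detector} is a total relation $R(z,x,x',y)$, with output $y$, that has the following two properties.
\begin{itemize}
\item For all $z$ and $x$ we have $R(z,x,z_a)=R(z,z_a,x)=R(z,x,x)$. We write $R_z(x)$ for this fibre and $\lo R_z(x)$ for its least element.
\item The value $\lo R_{01}(a)$ is Boolean and differs from $\lo R_{01}(\neg a)$. We call it the \emph{signal} of $R$.
\end{itemize}
By monotonicity, $\lo R(01,x,x')$ equals the signal only when $x=x'=a$.

\begin{lemma}\label{lem:detectors}
There is a $0$-detector and there is a $1$-detector.
\end{lemma}

\begin{proof}
Let $c=0^m1^m$ with $m$ large, and let $\phi(X)$ define $N_c$. Apply Lemma~\ref{lem:obstruction} to the false sentence $\forall X\forall\alpha\,\phi^\alpha$. Every $(X,\alpha)\in\Omega$ has $X\in\{c,\neg c\}$, since otherwise $X$, $\neg X$ and the constant tuples all lie in $N_c$. Fix such a point, and number the $m$ positions at which $X$ equals $a$.

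Negating a non-empty set $I$ of these positions takes us out of $\Omega$. Choose $i$ such that $\lo{\theta_i}\neq c_i$ at the new point. In the relation defined by $\theta_i$, put $x$ at the positions in $I$, and put $z_b$ at every other input whose value at the fixed point is $b$. Colour $I$ by $i$ and the resulting relation on $(z,x,y)$. The number of colours is bounded independently of $m$. By Ramsey's theorem for triangles there are $p<q<s$ such that the intervals $[p,q)$, $[q,s)$ and $[p,s)$ have the same colour. Putting $x$ on the first interval and $x'$ on the second gives an $a$-detector.
\end{proof}

\begin{proposition}\label{prop:hard}
Unless all value sets are preserved by one of the Boolean operations minimum, maximum, majority and minority, $\QCSP(\A)$ is co-NP-hard.
\end{proposition}

\begin{proof}
The sets $\{0\}$ and $\{1\}$ are value sets. So by Schaefer's theorem \cite{Schaefer}, some finite family of value sets has an NP-complete CSP. Take an instance on variables $X$. Each constraint has the form $\lo R(0,1,X')=c$ with $R$ total. Introduce a variable $y$ with the atom $R(z,X',y)$, and call $y$ pending, with target $c$.

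While there are three or more pending variables, two have the same target $a$. Feed them into an $a$-detector, and replace them by its output, whose target is the signal. At the end, impose $N_e$ on $z$ and the at most two pending variables, where $e$ consists of $0,1$ and their targets. Quantify $z$ and $X$ universally, and then the other variables existentially. This instance has linear size and uses a fixed finite set of definable relations.

If $X$ solves the CSP instance, then at $z=01$ all targets are forced and the sentence is false. Otherwise, let the existential player always choose least outputs. If $N_e$ failed at $z=01$, then every target would be met, and by monotonicity any Boolean tuple above $X$ would solve the CSP instance. It can fail elsewhere only if $\A$ is twisted and $z=10$, and this case is symmetric by Lemma~\ref{lem:basic}.
\end{proof}

We next rule out majority and minority. This requires a study of detectors at all four \emph{modes} $\mu=\mu_0\mu_1\in\{0,1\}^2$. We say that a detector $R$ is
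\begin{itemize}
\item \emph{open} at $\mu$ if $R_\mu(0)\cap R_\mu(1)\cap R_\mu(2)\neq\emptyset$;
\item a \emph{gate} at $\mu$ if $\lo R_\mu$ permutes $\{0,1\}$;
\item \emph{exact} at $\mu$ if $R_\mu(x)\cap R_\mu(2)=\emptyset$ for some Boolean $x$.
\end{itemize}
For a gate, the polynomial $\lo R(\mu,x,x')$ acts on Boolean inputs as AND, OR, NAND or NOR. Call a Boolean value $a$ \emph{free} if there is a polynomial $g$ such that, for all $x,x'\in A$, we have $g(x,x')=a$ iff $x=a$ or $x'=a$. Let $C_a=\{0,1\}^3\setminus\{(\neg a,\neg a,\neg a)\}$. If $a$ is free, then $C_a$ is a value set.

For a detector $R$ and a total relation $T(z,x,y)$, let $R;T$ be obtained by feeding the output of $R$ into $T$, with the same $z$. Suppose that $R$ has signal $c$, and that $\lo T_{01}(c)$ is Boolean and differs from $\lo T_{01}(\neg c)$. Then $R;T$ is a detector for the same value as $R$. A detector may itself serve as $T$, through its fibres $T_z(x)$. Call $R$ \emph{idempotent} if $(R;R)_z(x)=R_z(x)$ for all $z,x$. By finiteness, an $a$-detector with signal $a$ has an idempotent power.

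\begin{lemma}\label{lem:modes}
Let $R$ be an $a$-detector.
\begin{enumerate}
\item[(i)] If $R$ is open at every mode, then $C_a$ is a value set.
\item[(ii)] If $R_\mu(x)\cap R_\mu(2)=\emptyset$ with $x$ Boolean, then $x=\mu_a$, and this value is free.
\item[(iii)] If $R$ is idempotent, then at each mode it is open, a gate or exact.
\item[(iv)] If neither value is free, then $C_a$ is a value set or $R$ is a gate at some mode.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The relation $y\in R_z(x_1)\cap R_z(x_2)\cap R_z(x_3)$ is total by Lemma~\ref{lem:basic}. At $z=01$ and Boolean $x_i$, its least output is the signal iff some $x_i$ equals $a$.

(ii) The relation $R_z(x)\cap R(z,x',x'')\neq\emptyset$, with outputs $x',x''$, is total. At $z=\mu$ and $x=\neg\mu_a$ its fibre contains $(0,1)$ and $(1,0)$, and hence $(2,2)$. So $R_\mu(\neg\mu_a)$ meets $R_\mu(2)$, which gives the first assertion. Now define
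\begin{equation}\label{eq:D}
D(z,x,y)\iff R_z(x)\cap R(z,x,y)\neq\emptyset .
\end{equation}
Each fibre $D(z,x)$ contains $x$ and $z_a$. So $D(\mu,x)$ contains $2$ when $x\neq\mu_a$. The fibre $D(\mu,\mu_a)$ omits $2$ by hypothesis, and therefore equals $\{\mu_a\}$. The total relation $D(z,x,y)\wedge D(z,x',y)$, at $z=\mu$, shows that $\mu_a$ is free.

(iii) If $R$ is not open at $\mu$, then some fibre is a Boolean singleton $\{c\}$, and $R_\mu(c)=\{c\}$ by idempotence. If $R$ is not exact either, then $c\in R_\mu(2)$, so $c\notin R_\mu(\neg c)$. Idempotence gives $2\notin R_\mu(\neg c)$. Hence $R_\mu(\neg c)=\{\neg c\}$.

(iv) Fix detectors $O^0,O^1$ for $0,1$, with signals $o(0),o(1)$. Let $c$ be the signal of $R$, and put $b=o(c)$, so that $o(o(b))=b$. Let $L$ be an idempotent power of $O^b;O^{o(b)}$, and let $W=R;O^c;L$. Wherever $L$ is open, so is $W$. At any other mode $\mu$, parts (ii) and (iii) show that $L$ is a gate and is not exact, so $L_\mu(2)=A$. Then $W$ is open at $\mu$ unless both $\{0\}$ and $\{1\}$ occur among the fibres $(R;O^c)_\mu(x)$. In that case monotonicity makes $\lo R_\mu(0)$ and $\lo R_\mu(1)$ incomparable, so $R$ is a gate at $\mu$. If this never happens, apply (i) to $W$.
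\end{proof}

A gate generates the ternary AND or the ternary OR. So by Lemmas~\ref{lem:detectors} and~\ref{lem:modes}(iv), one of $C_0$ and $C_1$ is always a value set. Neither is preserved by majority or by minority. Proposition~\ref{prop:hard} therefore proves part 4 of Theorem~\ref{thm:precise}.

\subsection{P-membership}

By symmetry we may now assume that all value sets are Horn. Then $C_1$ is not a value set, and $1$ is not free. Also, AND is the only possible gate, since each of the other three generates OR. Thus, if a $1$-detector $R$ is a gate at $\mu$, then $\mu_1=1$ and $\lo R_\mu$ is the identity on $\{0,1\}$.

We identify a Boolean tuple with the set of positions at which it equals $1$. Each non-empty value set has a least member under inclusion.

\begin{lemma}\label{lem:zero}
Every $0$-set is closed under taking subsets.
\end{lemma}

\begin{proof}
Otherwise there is a unary polynomial $q$ with $q(1)=0\neq q(0)$. If $0$ were free, with witness $g$, then the $0$-set of $g(q(x),q(x'))$ would be $\{01,10,11\}$, which is not Horn. So neither value is free.

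There is a $1$-detector $R$ with signal $0$: take any $1$-detector and, if its signal is $1$, follow it by a total relation giving $q$ at $z=01$. By Lemma~\ref{lem:modes}(iv), $R$ is a gate at some mode, and this mode must be $11$. The polynomial $(u,x)\mapsto\lo R_{u1}(x)$ is then $0$ at $(0,1)$ and $(1,0)$, but not at $(0,0)$. Its $0$-set is not Horn.
\end{proof}

The next lemma says that the least member of a $1$-set can be read from a few fibres, and that there are two possible ways of reading it.

\begin{lemma}\label{lem:one}
One of the following holds simultaneously for all total relations $R(X,y)$ such that $g=\lo R$ has a non-empty $1$-set. Here $M$ denotes the least member of that set.
\begin{enumerate}
\item[(A)] If $g(X)=1$ and $x\in X$, then $R(X\setminus\{x\})$ is $\{0\}$ for $x\in M$ and $\{1\}$ for $x\notin M$.
\item[(B)] Either $R(\emptyset)=\{1\}$ and $M=\emptyset$; or $R(\emptyset)=\{0\}$, with $0\notin R(\{x\})$ for $x\in M$ and $R(\{x\})=\{0\}$ for $x\notin M$.
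\end{enumerate}
In both cases, $g(X)=1$ and $M\subseteq X'\subseteq X$ imply $g(X')=1$.
\end{lemma}

\begin{proof}
Suppose first that no unary polynomial has $q(1)=1$ and $q(0)=2$. If $g(X)=1$ and $X'\subseteq X$, then $g(X')$ is Boolean. If $M\not\subseteq X'$, it is not $1$. If $M\subseteq X'$, it is not $0$, by Lemma~\ref{lem:zero}. This gives (A) and the last assertion.

Now suppose that such a $q$ exists. A \emph{probe} is a $1$-detector $L$ with signal $1$ and $\lo L_{01}(0)=2$. Every $1$-detector has signal $1$ by Lemma~\ref{lem:zero}, and following it by a relation for $q$ gives a probe. Powers of probes are probes, so an idempotent probe exists.

\medskip\noindent\emph{Step 1. An idempotent probe $L$ is open or exact at each mode, and is exact at $00$. Wherever it is exact,}
\begin{equation}\label{eq:exact}
L_\mu(0)=\{0\},\qquad 0\notin L_\mu(2),\qquad \lo L_\mu(1)=\lo L_\mu(2)=2 .
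\end{equation}

If $L$ were a gate at $\mu$, then $\mu_1=1$ and $\lo L_\mu(0)=0$, so Lemma~\ref{lem:zero} would give $\lo L_{01}(0)=0$. Thus $L$ is open or exact at each mode.

Let $L$ be exact at $\mu$. As $1$ is not free, Lemma~\ref{lem:modes}(ii) shows that $\mu_1=0$, and that $L_\mu(2)$ misses $L_\mu(0)$ but meets $L_\mu(1)$. By monotonicity, $\lo L_\mu(2)=2$ and $L_\mu(0)$ is a Boolean singleton $\{c\}$. Idempotence gives $L_\mu(c)=\{c\}$, so $c=0$. The value $\lo L_\mu(1)$ is not $0$, as $L_\mu(1)$ meets $L_\mu(2)$, and it is not $1$, as $L$ is not a gate. This proves \eqref{eq:exact}.

By Lemma~\ref{lem:modes}(i), $L$ is exact at $00$ or at $10$. In the latter case, the relation $D$ defined from $L$ by \eqref{eq:D} has $\lo D(10,0)=0$. Lemma~\ref{lem:zero} gives $\lo D(00,0)=0$, so $L$ is exact at $00$ too.

\medskip\noindent Fix an idempotent probe $L$.

\medskip\noindent\emph{Step 2. If $g(X)=1$, $I\subseteq X$ and $g(X\setminus I)\neq1$, then $R(\emptyset)=\{0\}$ and $0\notin R(I)$.}

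Obtain $T(z,x,y)$ from $R$ by putting $x$ on $I$, $z_1$ on $X\setminus I$, and $z_0$ elsewhere. Then $P=L;T;L$ is a probe. Let $P'$ be an idempotent power of $P$, so that $P'$ satisfies \eqref{eq:exact} at $00$.

If $\lo T_{00}(0)\neq0$, then $\lo P_{00}(0)=\lo P_{00}(2)=2$, contrary to $P'_{00}(0)=\{0\}$. So $R(\emptyset)=T_{00}(0)=\{0\}$. Suppose that $0\in R(I)=T_{00}(1)$. The relation $T_z(x)\cap T_z(x')\neq\emptyset$, with output $x'$, is total. Its fibre at $z=00$, $x=0$ contains $0$ and $1$, and hence $2$. So $0\in T_{00}(2)$. It follows that $0\in P_{00}(2)$ and $0\in P_{00}(0)$. Hence $0\in P'_{00}(2)$, a contradiction.

\medskip\noindent\emph{Step 3. If $g(\emptyset)=0$ and $g(X)=1$, then $g(\neg X)=0$.}

Obtain $S(u,v,y)$ from $R$ by putting $v$ on $X$ and $u$ elsewhere. Then $\lo S(0,0)=0$ and $\lo S(0,1)=1$. Suppose that $\lo S(1,0)\neq0$, and consider
\[
J(z,u,v,y)\iff\exists w\exists w'\ \bigl(S(u,v,w)\wedge S(v,u,w')\wedge y\in L_z(w)\cap L_z(w')\bigr).
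\]
We check totality on Boolean inputs. If $u=v$, take $w=w'$. If $u\neq v$, the least choices of $w,w'$ lie in $\{1,2\}$, and $L_\mu(1)$ meets $L_\mu(2)$ at every mode by Step 1. Now $\lo J(01,u,v)$ is $1$ at $(0,1)$ and $(1,0)$, but is $2$ at $(0,0)$. Its $1$-set is not Horn, a contradiction.

\medskip
We can now conclude. If $g(\emptyset)\neq0$, then Step 2 shows that the $1$-set of $g$ is closed under subsets. This gives the first alternative in (B), and the last assertion. If $g(\emptyset)=0$, then Step 3 at $M$ and Lemma~\ref{lem:zero} give $R(I)=\{0\}$ for every $I$ disjoint from $M$. Step 2 at $M$ gives $0\notin R(\{x\})$ for $x\in M$. Finally, Step 2 with $I=X\setminus X'$ gives the last assertion.
\end{proof}

\begin{proposition}\label{prop:algorithm}
If $\A$ is tame and all its value sets are Horn, then $\QCSP(\A)$ is in P.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:one}, if $\lo R(X)=1$, then $M$ can be recovered from an \emph{arbitrary} choice of elements $\sigma(X')\in R(X')$. In the two cases, respectively,
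\begin{equation}\label{eq:read}
M=\{x\in X:\sigma(X\setminus\{x\})=0\},\qquad M=\{x:\sigma(\emptyset)=0\neq\sigma(\{x\})\}.
\end{equation}
Which formula applies depends only on $\A$.

Given $\forall X\exists Y\,\psi$, the algorithm records at most one set $M_y$ for each variable $y$. Initially $M_x=\{x\}$ for each universal variable $x$. A \emph{test point} is a union of at most $k$ recorded sets, the empty union included. For each test point $X$, do the following.
\begin{enumerate}
\item Run propagation at $X$, at $\neg X$, at each $X\setminus\{x\}$, at $\emptyset$ and at each singleton. Reject if any run fails.
\item For each existential variable $y$ that receives the value $1$ at $X$, compute a set by \eqref{eq:read}, taking for $\sigma$ the values of $y$ in these runs. If $M_y$ is not yet recorded, record this set. If it is recorded and differs from this set, reject.
\end{enumerate}
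Accept when all test points have been treated. There are polynomially many test points, so this takes polynomial time.

Suppose that the sentence is true. No run fails, by Lemma~\ref{lem:obstruction}. For each $y$, the projection $R(X,y)$ of $\psi$ is total. A value $1$ produced by propagation is forced, so every set computed for $y$ is the least member of the $1$-set of $\lo R$. Hence the algorithm accepts.

Conversely, suppose that it accepts. Let $\theta$ be a total unfolding, rooted at a copy of $y$, such that $\lo\theta$ has a non-empty $1$-set. We claim that $M_y$ is recorded and is the least member of that set. Note first the following consequence of Lemmas~\ref{lem:zero} and~\ref{lem:one}.
\begin{itemize}
\item[$(*)$] Let $\theta_1,\dots,\theta_l$, with $l\leq k$, be total unfoldings for which the claim holds, rooted at copies of $y_1,\dots,y_l$. If $X$ satisfies equations $\lo{\theta_i}(X)=c_i$ with $c_i$ Boolean, then so does the test point $\bigcup_{c_i=1}M_{y_i}\subseteq X$.
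\end{itemize}
We prove the claim by induction on the number of atoms. It holds for universal variables. Otherwise, let $X$ be the least member of the $1$-set, and run propagation on $\theta$ at $X$. By Lemma~\ref{lem:obstruction} this gives a solution, so some atom sets the root to $1$. The reasons for the external values of that atom are smaller total unfoldings. By $(*)$ they force the same values, and hence force the root to be $1$, at a test point contained in $X$. By minimality, $X$ is that test point. The solutions of $\psi$ found by the algorithm give solutions of $\theta$. So $y$ receives the value $1$ at $X$, and \eqref{eq:read}, applied to $\theta$, shows that the set computed for $y$ is $X$. This proves the claim.

If the sentence were false, then by $(*)$ the set $\Omega$ of Lemma~\ref{lem:obstruction} would contain a test point $X$. But the algorithm has found solutions at $X$, $\neg X$, $\emptyset$ and $\neg\emptyset$, a contradiction.
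\end{proof}

This completes the proof of Theorem~\ref{thm:precise}, and so of Theorem~\ref{thm:three}.

\section{A structure for which constants matter}\label{sec:example}

Let $\A=(\{0,1,2\};G,N)$, where
\begin{align*}
G(x,x',y)&\iff(y=0\leftrightarrow x=x'=0)\wedge(x=x'=1\rightarrow y=1),\\
N(x,x')&\iff(x,x')\neq(0,1).
\end{align*}

\begin{proposition}
$\Pol(\A)$ has EGP and $\QCSP(\A)$ is in P. The expansion of $\A$ by all constants has a co-NP-complete QCSP.
\end{proposition}

\begin{proof}
Two chains of $G$, joined by $N$, pp-define $A^m\setminus\{c\}$ for each non-constant Boolean tuple $c$. This gives EGP. It also gives flatness. Indeed, apply a surjective polymorphism to the matrix whose rows are all the preimages of $0$ and $1$. The result is such a tuple $c$, so it must be one of the columns.

Define $f(x,x',x'')$ to be $0$ if $x=x'=0$, to be $1$ if $x=x''=1$, and to be $2$ otherwise. This is an idempotent polymorphism. The operation $f(x,x',x')$ is the meet for $\sqsubseteq$, so fibres have least tuples. In the definition of a mighty structure, $D$ is therefore a singleton or contains $2$. In the latter case, for $b\in D$, apply $f$ to the tuples $(\alpha,b,b)$, $(0,\dots,0,b,2)$ and $(1,\dots,1,b,2)$ to obtain $(b,2)\in Q_\alpha$. So $P_0=P_1$. Thus $\A$ is tame, with or without constants.

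Consider $\A$ without constants. If $\phi$ defines a total relation, then $\exists\alpha_3\,\phi^\alpha$ is a total pp-formula, and by monotonicity it has the same least outputs as $\phi$ at $(\alpha_1,\alpha_2)=(0,1)$. So it suffices to examine total pp-formulas. Their atoms are conjunctions of Horn clauses in the statements ``$=0$'' and ``$=1$''. Zeros are derived only from zeros, so $0$-sets are closed under subsets. The value $y=1$ is derived iff $y$ is the output of a circuit of $G$-atoms and equalities whose inputs form a set $I$ of universal variables, all equal to $1$. Such a circuit also says that $y=0$ iff all of $I$ is $0$. By totality, all circuits for $y$ have the same set $I$. Hence all value sets are Horn.

With constants, the total relation $G(1,x,y)\wedge G(1,x',y)$ gives the $1$-set $\{01,10,11\}$, which is not Horn. The total relation $G(x,y,x)\wedge G(x',y,x')$ gives the $0$-set $\{00,01,10\}$, which is not dual Horn. Now apply Theorem~\ref{thm:precise}.
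\end{proof}

This structure falls under case (B) of Lemma~\ref{lem:one}. The probes behind that case cannot exist when there are constants. An idempotent probe is open at $01$, and with $z$ fixed to $01$ the proof of Lemma~\ref{lem:modes}(i) would make $C_1$ a value set.

\section{Discussion}

On three elements, omitting the constants changes the boundary of tractability but introduces no new complexity class. Our criteria refer to all total relations of $\A$. It would be pleasant to replace them by a finite list of polymorphism conditions, like the one obtained with constants in \cite{ZM}.

For larger domains, Theorem~\ref{thm:collapse} and the description of the Pspace-complete cases in \cite{ZhukPi2} reduce the classification of QCSPs to that of $\forall\exists$-sentences. Our treatment of those sentences uses the size of the domain in Lemma~\ref{lem:flat}, which leads to least outputs and so leaves the existential player no real choice. The DP-complete example on four elements suggests that she does have one there, and the four-element classification remains open.

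\end{document}
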